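# Monge–Ampère regularity without sections: complex Monge–Ampère and Hessian equations with rough densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact Kähler manifold, we prove that solutions of the complex Monge–Ampère equation lie in $W^{2,p}$ for every finite $p$ when the density is positive and continuous. When the density is only measurable and bounded between positive constants, they lie in $W^{2,1+\varepsilon}$. They are then also $C^{1,\alpha}$ in complex dimension two, and this fails in every higher dimension. For such measurable densities we also prove interior and global $C^{1,\alpha}$ and $W^{2,1+\varepsilon}$ estimates for the real $k$-Hessian equation, for every $k$.

## 1. Introduction

Call a measurable function $f$ *pinched* if $0<\lambda\le f\le\Lambda$. Strictly convex solutions of $\det D^2u=f$ have the following interior regularity.

- If $f$ is positive and continuous, then $u\in W^{2,p}$ for all $p<\infty$ (Caffarelli [C1]).
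- If $f$ is pinched, then $u\in C^{1,\alpha}$ (Caffarelli [C2]).
- If $f$ is pinched, then $u\in W^{2,1+\varepsilon}$ (De Philippis–Figalli–Savin [DFS] and Schmidt [S], after the $W^{2,1}$ theorem of [DF]).

The proofs rest on the affine geometry of sections. That geometry is not available for the complex Monge–Ampère equation or for $\sigma_k(D^2u)=f$. We extend the three theorems to these equations.

**Previous results: the complex equation.** On compact Kähler manifolds, Yau [Y] treated smooth densities and Kołodziej [K1] treated $L^p$ densities. Li, Wang and Zheng [LWZ] proved $C^{2,\alpha}$ estimates for positive $C^\alpha$ densities. For bounded densities, the result of Hu and Zhou [HZ] gives $C^{0,\beta}$ for $\beta<2/n$. Cheng and Xu [CX] proved $W^{2,p}$ estimates for small perturbations of a given smooth solution. To my knowledge, no $W^{2,p}$ estimate with $p>1$ was known for general positive continuous densities.

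**Previous results: Hessian equations.** Following Chen, Zhou and Zhu [CZZ], Lyu proved global $W^{2,p}$ and $C^{2,\alpha}$ estimates for positive continuous and Hölder densities, respectively, first for $k=2$ [L1] and then for $3\le k\le n-1$ [L3]. For pinched densities, $C^{1,\alpha}$ and $W^{2,1+\varepsilon}$ estimates are known when $k=2$ [He, L2]. When $3\le k\le n-1$, the known results for pinched densities are:

- Lipschitz regularity [He, LMZ];
- $W^{2,1}$ regularity [L4];
- $C^{1,\alpha}$ regularity of *convex* solutions of Dirichlet problems (Chen–Wang–Wu and Wu; see the account in [L2]).

### Results

**Theorem A.** Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$. Let $u$ be the bounded $\omega$-plurisubharmonic solution of
$$(\omega+i\partial\bar\partial u)^n=f\omega^n,\qquad \sup u=0 .$$
Suppose that $b\le f\le Kb$, where $b$ is a smooth positive function and $K\ge1$ is a constant.

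1. $u\in W^{2,p}(X)$ for $p=1+\frac1{2n^2K}$.
2. $u\in W^{2,p}(X)$ for every $p>1$ with $\log K<\frac1p-\log(1+\frac1p)$. In particular, if $f$ is positive and continuous, then $u\in W^{2,p}(X)$ for all $p<\infty$.
3. If $n=2$, then $u\in C^{1,\alpha}(X)$ with $\alpha=\frac1{20K}$.
4. If $n\ge3$, then $u\in C^{0,2/n}(X)$, even if one assumes only $0\le f\le\Lambda$. For each $\beta>2/n$ there is a pinched density on $X$ whose solution is not in $C^{0,\beta}$.

The norms are bounded in terms of $(X,\omega),b,K,p$, and in (4) in terms of $(X,\omega),\Lambda$.

In the real case, $2\le k\le n$, and a *solution* is a continuous $k$-convex function with Hessian measure $f\,dx$ [TW]. A smooth function is *admissible* if its Hessian lies in $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. In the next two theorems $f$ is pinched and $\varepsilon=c(n)\lambda/\Lambda$.

**Theorem B.** Let $\Omega\subset\mathbb R^n$ be smooth, bounded and strictly $(k-1)$-convex, and let $\varphi\in C^\infty(\partial\Omega)$. The solution of $\sigma_k(D^2u)=f$ with $u=\varphi$ on $\partial\Omega$ satisfies
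$$\|u\|_{C^{1,\varepsilon}(\overline\Omega)}+\|u\|_{W^{2,1+\varepsilon}(\Omega)}\le C(n,\lambda,\Lambda,\Omega,\varphi).$$

Following [CW], call $u$ *strictly $k$-convex at $x_0$* if there are a ball $B$ with $x_0\in B\Subset\Omega$ and an admissible $h\in C^\infty(\overline B)$ such that $h<u$ on $\partial B$ and $h(x_0)>u(x_0)$.

**Theorem C.** Let $u$ solve $\sigma_k(D^2u)=f$ in an open set $\Omega\subset\mathbb R^n$.

1. $u\in C^{1,\varepsilon}\cap W^{2,1+\varepsilon}$ near every point at which it is strictly $k$-convex.
2. With no strictness assumption, for $\Omega'\Subset\Omega$ and $t\ge2$,
$$\int_{\Omega'\cap\{\Delta u>t\}}\Delta u\le C(\log t)^{-1/2}.$$

For $k\ge3$, strictness cannot be dropped from (1); see [M] and [L4, §1]. Part (2) gives $D^2u\in L\log^sL$ locally for every $s<1/2$. This quantifies the $W^{2,1}$ theorem of [L4]; for $k=n$, Mooney [M] obtained some $s(n)>0$.

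Wang's examples [W] show that $\varepsilon$ must tend to zero as $\Lambda/\lambda\to\infty$. We do not claim that our Sobolev or $C^{1,\alpha}$ exponents are optimal, and we do not pursue minimal boundary regularity.

### Method

For the Sobolev estimates we truncate $u$ at Hessian height $P$ by an obstacle problem. The truncation remains admissible, and its Hessian has size $P$ wherever it differs from $u$. Conservation of mixed volumes then gives a reverse Hölder inequality. A different truncation, combined with mixed Hessian measures and inequality (4.1) below, underlies Lyu's $W^{2,1}$ theorem [L4]. In the Kähler case we prove admissibility by a penalization modelled on Berman's [B].

The real $C^{1,\alpha}$ estimate comes from a three-point maximum principle in the spirit of Ishii–Lions [IL]. It is localized by a case distinction resembling that of Chou–Wang [CW]. The boundary argument uses rigid motions, as in [CNS], and a thin-layer comparison, as in [L1].

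## 2. A self-improvement lemma

Put $\theta(x)=x-1-\log x\ge0$.

**Lemma 1.** Let $\mu$ be a finite measure of mass $|\mu|$, and let $T>0$ be measurable. Let $E_P$, for $P\ge P_0\ge1$, be decreasing measurable sets that are empty for large $P$. Define
$$M(x)=\sup\big(\{P_0\}\cup\{P:x\in E_P\}\big).$$
Let $1<p<\gamma$, and assume that one of the following holds for all $P\ge P_0$.

(a) For positive constants with $a_1a_2(1-p^{-2})<1$,
$$\int_{E_P}\frac PT\,d\mu\le a_1\mu(E_P)+C_0P^{-\gamma},\qquad \int_{E_P}\frac TP\,d\mu\le a_2\mu(E_P)+C_0P^{-\gamma}.$$

(b) $\int_{E_P}\theta(P/T)\,d\mu\le\kappa\,\mu(E_P)$, where $0\le\kappa<\frac1p-\log(1+\frac1p)$. In this case set $C_0=0$.

Then $\int M^p\,d\mu\le C(P_0^p|\mu|+C_0)$, where $C$ depends only on $p,\gamma,a_1,a_2,\kappa$.

*Proof.* In both cases,
$$\int_{E_P}\Theta(P/T)\,d\mu\le\kappa\mu(E_P)+CC_0P^{-\gamma}.$$
In (a) we take $\Theta(x)=x/a_1+1/(a_2x)$ and $\kappa=2$. In (b) we take $\Theta=\theta$. Set
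$$\kappa'=\inf_{x>0}\int_{s_0}^1\Theta(sx)\,ps^{p-1}ds .$$
The minimization is explicit. As $s_0\to0$, $\kappa'$ tends to $2[a_1a_2(1-p^{-2})]^{-1/2}$ in (a), and to $\frac1p-\log(1+\frac1p)$ in (b). Fix $s_0>0$ with $\kappa'>\kappa$.

Multiply the hypothesis by $pP^{p-1}$, integrate over $P\ge P_0$, and substitute $P=sM$. This gives
$$\kappa'\int_{\{M>P_0/s_0\}}M^p\,d\mu\le\kappa\int M^p\,d\mu+CC_0 .$$
Since $M$ is bounded, the integral on the right can be absorbed. ∎

The numerical condition in (a) holds whenever $p\le1+1/(2a_1a_2)$.

## 3. Proof of Theorem A

Write $\omega_\psi=\omega+i\partial\bar\partial\psi$ and $S_\psi=\operatorname{tr}_\omega\omega_\psi=n+\Delta\psi$.

Approximate $f$ in $L^2$ by smooth positive densities. Their solutions are smooth [Y], are uniformly bounded, and converge uniformly to $u$ [K1, K2]. All the numerical conditions below survive a slight increase of $K$. It therefore suffices to prove a priori estimates when $u$ is smooth and $b<f\le Kb$.

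We use the Aubin–Yau inequality in the following form. There is $A=A(X,\omega)\ge1$ such that, if $\omega_\psi>0$ and $\omega_\psi^n=e^F\omega^n$, then
$$\Delta_{\omega_\psi}(\log S_\psi-A\psi)\ge\operatorname{tr}_{\omega_\psi}\omega-An+\frac{\Delta F}{S_\psi}.\tag{3.1}$$

### 3.1. The truncation

Let $P\ge n$. Call $w\in\bigcap_{q<\infty}W^{2,q}$ a *$P$-majorant* if $w\ge u$ and $S_w\le Pe^{Aw}$ almost everywhere.

Choose a smooth $\vartheta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $j\ge1$, the semilinear equation
$$S_w=\vartheta(j(w-u))\,Pe^{Aw}$$
has the subsolution $u$ and the supersolution $1$. It therefore has a smooth solution between them. These solutions are $P$-majorants and are bounded in every $W^{2,q}$. A subsequence converges uniformly to a $P$-majorant $v=v_P$ with $S_v\ge0$ and
$$S_v=Pe^{Av}\quad\text{on }E_P:=\{v>u\}.\tag{3.2}$$
In particular, $v$ is smooth on $E_P$.

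The function $v$ is the least $P$-majorant. Indeed, for any other majorant $w$ we have $\Delta(v-w)>0$ on $\{v>w\}$, and testing with $(v-w)_+$ shows that this set is empty. Consequently $v_P\le0$, $v_P$ decreases in $P$, and $v_P=u$ for large $P$.

The main point is that this semilinear construction preserves the Monge–Ampère inequality.

**Lemma 2.** There are $P_0$ and $C$, depending only on $(X,\omega)$, $\sup f$ and $\|\Delta\log b\|_\infty$, such that for $P\ge P_0$,
$$\omega_v>0\ \text{ and }\ \omega_v^n\ge b\,\omega^n\ \text{ a.e.},\qquad 0\le v-u\le CP^{-1/(n-1)}.$$

*Proof.* Fix a smooth $P$-majorant $w$. For small $\epsilon>0$, solve
$$\omega_\psi^n=b\,e^G\omega^n,\qquad G=e^{(\psi-w)/\epsilon},\qquad\omega_\psi>0.$$
Yau's theorem [Y, Theorem 4] solves $\omega_\psi^n=e^{F(x,\psi)}\omega^n$ whenever $F$ is smooth and nondecreasing in its second variable, and the two sides have equal mass for some smooth function. Here that function can be taken to be $w$ plus a constant, because $\int b\,\omega^n<\int\omega^n$.

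At a maximum of $\psi-w$ we have $\omega_\psi\le\omega_w$, so $G$ is bounded above there. At a minimum of $\psi-u$ we have $G\ge\min\log(f/b)>0$. Since $w\ge u$, it follows that
$$u-C'\epsilon\le\psi\le w+C'\epsilon,\tag{3.3}$$
where $C'$ may depend on $u$ and $w$ but not on $\epsilon$.

Fix $0<\eta<1$. We claim that $S_\psi\le(1+\eta)Pe^{A\psi}$ for small $\epsilon$. Suppose not, and consider a maximum point of $\log S_\psi-A\psi$. There $S_\psi\ge cP\ge|\Delta\log b|$, provided $P_0$ is large. Also $\Delta G\ge G(S_\psi-S_w)/\epsilon$. Hence (3.1) gives
$$\operatorname{tr}_{\omega_\psi}\omega+\frac G\epsilon\Big(1-\frac{S_w}{S_\psi}\Big)\le An+1,\qquad \frac{S_w}{S_\psi}\le\frac{e^{A(w-\psi)}}{1+\eta}=\frac{G^{-A\epsilon}}{1+\eta}.$$
If $G\ge\epsilon^2$, the factor in parentheses is at least $\eta/4$ for small $\epsilon$, so $G\le C\epsilon/\eta$. If $G<\epsilon^2$, the second term is at least $-O(\epsilon)$, because $w-\psi$ is bounded. In both cases $G\le1$ and $\operatorname{tr}_{\omega_\psi}\omega\le An+2$ for small $\epsilon$. Thus
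$$cP\le S_\psi\le b\,e^G(\operatorname{tr}_{\omega_\psi}\omega)^{n-1}\le C,$$
which is false for $P\ge P_0$. The claim follows.

By the claim and (3.3), $\psi+\eta/A$ is a $P$-majorant for small $\epsilon$. Therefore
$$v-\eta/A\le\psi\le w+C'\epsilon .$$
Let $\epsilon\to0$, $\eta\to0$ and $w\to v$. We obtain potentials $\psi_j\to v$, uniformly, whose forms $\omega_{\psi_j}$ are bounded and so converge weakly to $\omega_v$. The set of positive Hermitian matrices with determinant at least $b(x)$ is closed and convex. This proves the first assertion.

For the second, take $s=C_1P^{-1/(n-1)}\le1/2$, and let $x$ maximize $(1-s)v-u$. If $x\in E_P$, then $\omega_u\ge(1-s)\omega_v+s\omega$ at $x$. Hence
$$f(x)\ge\tfrac12s^{n-1}S_v(x)\ge cC_1^{n-1},$$
which is impossible for large $C_1$. So $v(x)=u(x)$, and $(1-s)v-u\le s\|u\|_\infty$ everywhere. Since $v\le0$, we get $v-u\le s\|u\|_\infty$. ∎

Given a small $\eta>0$, increase $P_0$ so that
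$$1\le e^{A(v_P-u)}\le1+\eta\qquad(P\ge P_0).\tag{3.4}$$

### 3.2. Parts (1) and (2)

Put $T=e^{-Au}S_u$ and $\mu=\omega_u^n$. Almost everywhere off $E_P$ we have $\omega_v=\omega_u$, and hence $T\le P$. So $T\le M$ almost everywhere, with $M$ as in Lemma 1.

The forms $\omega_v^j\wedge\omega_u^{n-j}$ have the same total mass and agree almost everywhere off $E_P$. Therefore
$$\int_{E_P}\omega_v^j\wedge\omega_u^{n-j}=\mu(E_P),\qquad 0\le j\le n.\tag{3.5}$$

On $E_P$, let $t_1\le\dots\le t_n$ be the eigenvalues of $\omega_v$ with respect to $\omega_u$. Lemma 2 gives $\prod t_i\ge1/K$. By (3.2),
$$r:=\frac{S_v}{S_u}=e^{A(v-u)}\frac PT\in[t_1,t_n].$$
Using (3.4), and (3.5) with $j=1$ and $j=n-1$, we find
$$\int_{E_P}\frac PT\,d\mu\le\int_{E_P}\sum_i t_i\,d\mu=n\mu(E_P),$$
$$\int_{E_P}\frac TP\,d\mu\le(1+\eta)K\int_{E_P}\sum_i t_i^{-1}\,\omega_v^n=(1+\eta)nK\mu(E_P).$$
Since $\theta$ is convex and nonnegative, we also have
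$$\theta(r)\le\sum_i\theta(t_i)\le\sum_it_i-n+\log K .$$
Moreover $\theta(P/T)\le\theta(r)+\eta$. Hence
$$\int_{E_P}\theta(P/T)\,d\mu\le(\log K+\eta)\,\mu(E_P).$$

For small $\eta$, Lemma 1 now bounds $\|\Delta u\|_{L^p}$ for the exponents in (1) and (2). The Calderón–Zygmund estimate gives the $W^{2,p}$ bounds.

Finally, if $f$ is positive and continuous, then for every $K>1$ there is a smooth $b$ with $b\le f\le Kb$. So every finite $p$ is allowed.

### 3.3. Part (3)

Write $v_j$ and $E_j$ for the truncation and its set at $P=2^jP_0$. Rescaled interior estimates for the Laplacian give
$$\|g\|_{C^\beta}\le C\|g\|_\infty^{1-\beta/2}\big(\|g\|_\infty+\|\Delta g\|_\infty\big)^{\beta/2},\qquad1\le\beta<2.\tag{3.6}$$

Let $n=2$ and $\gamma=1+\frac1{9K}$, and set
$$\Sigma_N=\sum_{j=0}^N2^{\gamma j}(v_j-u).$$
This is a positive multiple of $V-u$, where $V=\sum c_jv_j$ is a convex combination with $c_j=2^{\gamma(j-N)}c_N$ and $c_N\ge1/2$.

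On $E_N$, all of $v_0,\dots,v_N$ are smooth. There $\omega_{v_j}\ge(b/S_{v_j})\,\omega$ by Lemma 2, and $S_{v_N}/S_{v_j}\ge2^{N-j-1}$ by (3.2) and (3.4). Thus, on $E_N$,
$$\omega_V^2\ge2c_N\sum_{j<N}c_j\,\omega_{v_N}\wedge\omega_{v_j}\ge\frac b8\sum_{i=1}^N2^{-(\gamma-1)i}\,\omega^2 .$$
The infinite series is at least $9K$. So $\omega_V^2>\omega_u^2$ on $E_N$ once $N\ge N_0(K)$.

It follows that $\Sigma_N$ attains its maximum outside $E_N$, where it equals $\Sigma_{N-1}$. By induction, $\Sigma_N\le C$ for all $N$. In particular,
$$\|v_j-u\|_\infty\le C2^{-\gamma j},\qquad\|\Delta v_j\|_\infty\le C2^j .$$
By (3.6), the series $\sum(v_{j+1}-v_j)$ converges in $C^{1,\alpha}$ for every $\alpha<\frac{\gamma-1}{\gamma+1}=\frac1{18K+1}$. This proves (3).

### 3.4. Part (4)

For a smooth positive $f$, take the constant $b=\frac12\min f$. The constants in Lemma 2 then depend only on $(X,\omega)$ and $\sup f$. Put $\gamma=1/(n-1)<1$. Summing (3.6) with $\beta=1$ over the successive differences gives $\|\nabla v_j\|_\infty\le C2^{j(1-\gamma)/2}$. For points at distance $r$,
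$$|u(x)-u(y)|\le C2^{-\gamma j}+Cr\,2^{j(1-\gamma)/2}.$$
Choosing $2^{-j(1+\gamma)/2}\asymp r$ gives the bound $Cr^{2/n}$.

For the examples we use the standard weighted Kähler cones. Take $a_i>0$ with $\sum a_i=n$, and define $\rho=e^\phi$ on $\mathbb C^n\setminus\{0\}$ by
$$\sum_i|z_i|^2\rho^{-a_i}=1 .$$
Differentiating twice shows that the Levi form of $\phi$ is $\sum c_i(z)|dz_i-a_iz_i\partial\phi|^2$ with $c_i>0$. Hence $\rho$ is strictly plurisubharmonic.

The dilations $z_i\mapsto t^{a_i}z_i$ multiply $\rho$ by $t^2$ and leave $\det(\rho_{i\bar j})$ invariant. This determinant is therefore pinched. On the other hand, $\rho(z_1,0,\dots,0)=|z_1|^{2/a_1}$, and $a_1$ can be taken arbitrarily close to $n$.

To place $\rho$ on $X$, take a coordinate ball in which $\omega=i\partial\bar\partial\phi_0$, and a cutoff $\chi$ equal to one near $0$. Form the regularized maximum of $\phi_0+\epsilon\chi\log|z|$ and $\rho-C$, with $\epsilon$ small and $C$ large. It equals $\phi_0$ near the boundary of the ball and $\rho-C$ near $0$. Away from $0$ it is smooth and strictly plurisubharmonic. Since it is bounded, it has no Monge–Ampère mass at $0$. Subtracting $\phi_0$ and extending by zero gives the example. ∎

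## 4. Preliminaries for the Hessian equation

Normalize $\lambda=1$ and write $K=\Lambda/\lambda$.

On a ball, or on the domain of Theorem B, approximate $f$ in $L^n$ and the boundary values uniformly by smooth data, keeping $1\le f\le K$. The resulting solutions are smooth up to the boundary [CNS]. They form a uniformly Cauchy sequence by the Alexandrov maximum principle, because the linearization of $\sigma_k^{1/k}$ has determinant bounded below. Their limit is $u$, by weak continuity and comparison for Hessian measures [TW].

We may therefore assume from now on that $u$ is smooth and admissible, with $1\le\sigma_k(D^2u)\le K$.

We use the following standard facts [G, CNS]. The cone $\Gamma_k$ is convex, and $\sigma_k^{1/k}$ is concave on it. On $\Gamma_k$, the matrix $\sigma_k^{ij}=\partial\sigma_k/\partial A_{ij}$ is positive definite, and the Frobenius norm satisfies $|A|\le\operatorname{tr}A$. Adding an element of $\overline\Gamma_k$ does not decrease $\sigma_k$.

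For $A\in\Gamma_k$ and $B\in\overline\Gamma_k$, the roots of $t\mapsto\sigma_k(tA-B)$ are nonnegative, and $tA-B\in\overline\Gamma_k$ from the largest root onwards. The sum of the roots is $m=\sigma_k^{ij}(A)B_{ij}/\sigma_k(A)$. Thus
$$mA-B\in\overline\Gamma_k,\qquad\text{and so}\qquad\sigma_k^{ij}(A)B_{ij}\ge\sigma_k(A)\frac{\operatorname{tr}B}{\operatorname{tr}A}.\tag{4.1}$$

Given a unit vector $e$, write $\zeta=\zeta'+\zeta_1e$ with $\zeta'\perp e$. For a symmetric matrix $X$, put $X[\zeta]=X\zeta\cdot\zeta$ and $X_{11}=X[e]$. Let $X'$ be the restriction of $X$ to $e^\perp$, and let $X'\oplus a$ be the form $X[\zeta']+a\zeta_1^2$. Then
$$\sigma_k(X'\oplus a)=\sigma_k(X')+a\,\sigma_{k-1}(X').$$
If $X\in\Gamma_k$, then $X'\in\Gamma_{k-1}$. Averaging $X$ with its reflection in $e^\perp$ also gives
$$X'\oplus a\in\Gamma_k,\qquad\sigma_k(X'\oplus a)\ge\sigma_k(X)\qquad\text{for all }a\ge X_{11}.\tag{4.2}$$

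**Lemma 3.** Let $X\in\Gamma_k$.

(i) Suppose $\sigma_k(X)\ge1$ and $X_{11}\le\vartheta P$, where $0<\vartheta\le\frac12$ and $\vartheta P\ge1$. Then $\sigma_k(X'\oplus P)\ge c(n)/\vartheta$.

(ii) Suppose $\lambda_{\min}(X)\le-\vartheta|X|$ with $\vartheta>0$. Then $X+a(e\otimes e-cI)\in\Gamma_k$ for all $0\le a\le|X|$, where $c=c(n,\vartheta)>0$.

*Proof.* (i) Put $\sigma=\sigma_{k-1}(X')>0$. By (4.2) and Maclaurin's inequality,
$$1\le\sigma_k(X')+\vartheta P\sigma\le C\sigma^{k/(k-1)}+\vartheta P\sigma .$$
Hence $\sigma\ge c/(\vartheta P)$. Now use $\sigma_k(X'\oplus P)\ge(1-\vartheta)P\sigma$.

(ii) By convexity and compactness, it suffices to show that $X+e\otimes e\in\Gamma_k$ whenever $X\in\overline\Gamma_k$ has a negative eigenvalue. Suppose not. Let $\lambda$ be the eigenvalue vector of $X$, and let $(\lambda|i)$ omit its $i$-th entry. In an eigenbasis,
$$0=\sigma_k(X+e\otimes e)=\sigma_k(\lambda)+\sum_i\sigma_{k-1}(\lambda|i)\,e_i^2,$$
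and every term is nonnegative. So $\sigma_{k-1}(\lambda|i)=\sigma_k(\lambda|i)=0$ for some $i$.

By Rolle's theorem applied to $\prod_{j\ne i}(s+\lambda_j)$, at most $k-2$ entries of $(\lambda|i)$ are nonzero. Thus $X$ has rank at most $k-1$, so $\sigma_j(X)\ge0$ for every $j\le n$. This forces $X\ge0$, a contradiction. ∎

Gradient bounds for bounded densities are known [He, LMZ]. We include a short proof of the form we need.

**Lemma 4.** $|Du(x_0)|\le C(n)\big(r^{-1}\operatorname{osc}_{B_r(x_0)}u+K^{1/k}r\big)$.

*Proof.* Rescale to $B_1(0)$, and put $m=\operatorname{osc}u$ and $g(r)=r-\frac13r^{3/2}$. For $N\ge m$, consider
$$u(x)-u(y)-4Ng(|x-y|)-4m|y|^2,\qquad |y|,\ |x-y|\le\tfrac12 .$$
A positive maximum must be interior, with $x\ne y$. At such a maximum put $e=(x-y)/|x-y|$, $X=D^2u(x)$ and $Y=D^2u(y)$.

Note that $g''\le-1/4$. Vary $(x,y)$ in the directions $(e,0)$ and $(\zeta',\zeta)$ to get
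$$X_{11}\le-N,\qquad Y\ge X'\oplus N-8mI .$$
This is impossible if $k=n$. If $k<n$, (4.2) gives $\sigma_k(X')>N\sigma_{k-1}(X')>0$. Apply (4.1) on $e^\perp$ with $B=I$ to obtain $X'-(N/n)I\in\overline\Gamma_k$. Hence $Y-(N/n-8m)I\in\overline\Gamma_k$.

For $N=C(n)(m+K^{1/k})$, this contradicts $\sigma_k(Y)\le K$. The function is therefore nonpositive. Taking $y=0$ proves the lemma. ∎

## 5. The three-point maximum principle

**Proposition 5.** Let $\alpha=c(n)/K$ with $c(n)$ small. Let $D$ be a bounded domain, $d=\operatorname{dist}(\cdot,\partial D)$, and $u,h\in C^\infty(\overline D)$ with $h$ admissible. Suppose that $|Du|,|Dh|\le L_0$ and that $h\le u$ on $\partial D$. Put $\eta=h-u$. If $\eta(z)>0$ and $|\xi|\le d(z)/4$, then
$$\eta(z)\,\big[u(z+\xi)+u(z-\xi)-2u(z)\big]\le C|\xi|^{1+\alpha},$$
where $C=C(n,K,L_0,\operatorname{diam}D)$.

*Proof.* For $\eta(z)>0$, $0<r=|\xi|\le d(z)/2$ and $0<t<1$, set
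$$x=z+(1-t)\xi,\qquad y=z-t\xi,\qquad q=t(1-t),$$
$$\delta=tu(x)+(1-t)u(y)-u(z).$$
It suffices to bound
$$L=\sup\frac{\eta(z)\,\delta}{q^{1-\alpha}r^{1+\alpha}} .$$
Since $\delta\le\|D^2u\|_\infty qr^2$, a positive supremum is attained.

Suppose that $L\to\infty$ along a sequence of data obeying fixed bounds. The notation $o(1)$ refers to this sequence. We have $\delta\le2L_0qr$ and $\eta\le2L_0d$. At the maximum, therefore, $Lr^\alpha\le2L_0\eta$. It follows that $r/\eta$, $r/d$ and $\delta/\eta$ are $o(1)$, and
$$P:=\frac\delta{qr^2}\to\infty,\qquad\ell:=\frac{rD\eta(z)}{\eta(z)}=o(1).$$
With $\Psi=Lq^{1-\alpha}r^{1+\alpha}/\eta(z)$, the function $\delta-\Psi$ has an interior maximum equal to zero.

Let $X,Y,Z$ be the Hessians of $u$ at $x,y,z$. Put $e=\xi/r$, $s=1-2t$ and
$$\widetilde Z=Z-\frac\delta\eta D^2\eta=\Big(1+\frac\delta\eta\Big)Z-\frac\delta\eta D^2h .$$
Since $h$ is admissible, for large $L$ we have
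$$B\in\overline\Gamma_k,\ \ B\le\widetilde Z\quad\Longrightarrow\quad\sigma_k(B)\le2K.\tag{5.1}$$

**Step 1: the second variation.** Differentiating in $\xi$ gives
$$Du(x)-Du(y)=(1+\alpha)Pr\,e .$$
Now vary $(z,\xi,t)$ linearly with velocity $(\zeta,w,\tau/r)$. Then
$$\dot x=\zeta-\tau e+(1-t)w,\qquad\dot y=\zeta-\tau e-tw,\qquad\ddot x=\ddot y=-2\tau w/r .$$
Direct differentiation gives
$$\ddot\delta=tX[\dot x]+(1-t)Y[\dot y]-Z[\zeta]+2(1+\alpha)P\tau(\zeta_1-\tau+sw_1)$$
and
$$\frac1P\Big(\ddot\Psi+\frac\delta\eta D^2\eta[\zeta]\Big)=-(1-\alpha)\Big(2+\frac{\alpha s^2}q\Big)\tau^2+2(1-\alpha)s\tau\big((1+\alpha)w_1-\ell\cdot\zeta\big)+qR,$$
where
$$R=(1+\alpha)(\alpha w_1^2+|w'|^2)-2(1+\alpha)w_1\,\ell\cdot\zeta+2(\ell\cdot\zeta)^2 .$$
The inequality $\ddot\delta\le\ddot\Psi$ thus reads
$$\widetilde Z[\zeta]\ge tX[\dot x]+(1-t)Y[\dot y]+P\mathcal Q,\tag{5.2}$$
with
$$\begin{aligned}\mathcal Q={}&2(1+\alpha)\tau(\zeta_1-\tau)+(1-\alpha)\Big(2+\frac{\alpha s^2}q\Big)\tau^2\\&+2s\tau\big[\alpha(1+\alpha)w_1+(1-\alpha)\,\ell\cdot\zeta\big]-qR .\end{aligned}$$

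**Step 2: bounds at the endpoints.** Taking $\zeta=0$ and $\tau=0$ gives $(1-t)X+tY\le2PI$. Taking traces,
$$(1-t)|X|+t|Y|\le2nP.\tag{5.3}$$
Next take $\zeta=0$, $w=e$, $\tau=-t$, so that $\dot x=e$ and $\dot y=0$. This gives
$$X_{11}\le\alpha P\Big[3(1+\alpha)+(3-9\alpha)t-\frac{1-\alpha}{1-t}\Big].$$
The argument is symmetric in $(x,t)$ and $(y,1-t)$. For $\alpha\le1/3$ we obtain
$$X_{11}\le\alpha(1-\alpha)P\Big(6-\frac1{1-t}\Big),\qquad Y_{11}\le\alpha(1-\alpha)P\Big(6-\frac1t\Big).\tag{5.4}$$
In particular, $X_{11},Y_{11}\le6\alpha P$.

**Step 3: large negative eigenvalues are impossible.** Suppose that
$$t\ge\tfrac1{12}\quad\text{and}\quad\lambda_{\min}(X)\le-\frac{\alpha P}{4(1-t)}.\tag{5.5}$$
By (5.3), Lemma 3(ii) applies with $\vartheta=\alpha/(8n)$ and $a=\alpha P/4$. Together with (4.2), it gives
$$X'\oplus P-c_\alpha PI\in\Gamma_k .$$
Also $Y'\oplus P\in\Gamma_k$. Taking $w=0$ and $\tau=\zeta_1$ in (5.2) yields
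$$\widetilde Z\ge t(X'\oplus P)+(1-t)(Y'\oplus P)-o(1)PI .$$
The right side is an element of $\Gamma_k$ plus a fixed positive multiple of $PI$. Since $P\to\infty$, this contradicts (5.1).

Thus (5.5) is false, and so is its analogue for $Y$. By (5.4), $t>11/12$ would imply (5.5). Hence
$$\tfrac1{12}\le t\le\tfrac{11}{12},\qquad X,Y\ge-NI\ \text{ with }N=3\alpha P,\qquad|X|,|Y|\le24nP .$$

**Step 4: moving the endpoints in tilted hyperplanes.** Put $m=\ell\cdot\zeta'$, and take $\tau=\zeta_1$ and $w=22me$. Then
$$\dot x=\zeta'+22(1-t)me,\qquad\dot y=\zeta'-22t\,me .$$
Since $\ell\cdot\zeta=m+o(1)\zeta_1$ and $42q\ge3$, we have
$$\mathcal Q=2\zeta_1^2+2s\zeta_1m+42qm^2+\big(O(\alpha)+o(1)\big)(\zeta_1^2+m^2)\ge\zeta_1^2+\tfrac12m^2,$$
provided $\alpha$ is below an absolute constant. For such small $\alpha$, the quantity $\frac12Pm^2$ dominates both $N\dot x_1^2$ and $N\dot y_1^2$. So (5.2) gives
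$$\widetilde Z\ge t(\widehat X\oplus P)+(1-t)(\widehat Y\oplus P),\tag{5.6}$$
where $\widehat X[\zeta']=X[\dot x]+N\dot x_1^2$ and $\widehat Y[\zeta']=Y[\dot y]+N\dot y_1^2$.

The map $\zeta'\mapsto\dot x$ sends $e^\perp$ onto a hyperplane $H$ with unit normal $\nu=e+o(1)$. It does not decrease lengths, and
$$(\widehat X+NI)[\zeta']=(X+NI)[\dot x].$$
Since $X+NI\ge0$, the min–max principle shows that the eigenvalues of $\widehat X$ dominate those of $X|_H$.

Moreover, $X[\nu]\le X_{11}+o(1)P\le7\alpha P$. By (4.2) and Lemma 3(i), applied with $\nu$ in place of $e$,
$$\widehat X\oplus P\in\Gamma_k,\qquad\sigma_k(\widehat X\oplus P)\ge c_1(n)/\alpha .$$
The same holds for $\widehat Y$. Concavity, (5.6) and (5.1) now give $c_1(n)/\alpha\le2K$. This contradicts the choice of $\alpha$. ∎

Suppose now that $B_{32r}(x_0)\subset D$ and that $\eta\ge\eta_0>0$ on $B_{2r}(x_0)$. Average Proposition 5 over spheres and use $\Delta u\ge0$. This gives
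$$\int_{B_a(z)}\Delta u\le C\eta_0^{-1}a^{n-1+\alpha}\qquad(z\in B_{2r}(x_0),\ a\le3r).$$
Split $u$ into the Newtonian potential of $\mathbf 1_{B_{2r}(x_0)}\Delta u$ and a function harmonic in $B_{2r}(x_0)$. Morrey's estimate for the first part and interior estimates for the second give
$$[Du]_{C^\alpha(B_r(x_0))}\le C(\eta_0^{-1}+r^{-\alpha}).\tag{5.7}$$

## 6. Sobolev estimates and proof of Theorem C

**Proposition 6.** Let $D$ be bounded, let $0<s<1$, and put $D_s=\{x\in D:\operatorname{dist}(x,\partial D)>s\}$. Suppose that $|u|\le L$ and that $u$ is $L$-Lipschitz on $D$.

(a) For $t\ge2$, $\int_{D_s\cap\{\Delta u>t\}}\Delta u\le C_s(\log t)^{-1/2}$.

(b) If also $[Du]_{C^\alpha(D)}\le L$ with $0<\alpha<1$, then
$$\int_{D_s}(\Delta u)^p\le Cs^{-N}\qquad\text{for }p=1+\min\Big\{\alpha,\frac1{2n^2K}\Big\}.$$

Here $N=N(n)$. The constant $C$ depends only on $n,K,L,\alpha,\operatorname{diam}D$, and $C_s$ depends only on $n,K,L,\operatorname{diam}D,s$.

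*Proof.* Extend $u$ to an $L$-Lipschitz function on $\mathbb R^n$. For $P\ge P_0=1+8L/s$, define $v=v_P$ by requiring $v-\frac P2|x|^2$ to be the concave envelope of $u-\frac P2|x|^2$. This is a Lasry–Lions regularization [LL]. Explicitly,
$$v(x)=\max\Big\{\sum_it_i\Big(u(x_i)-\frac P2|x_i-x|^2\Big):\ t_i>0,\ \sum_it_i=1,\ \sum_it_ix_i=x\Big\}.$$
A single paraboloid with Hessian $PI$ touches $u$ from above at all the optimal points $x_i$. Hence $|x_i-x|\le2L/P$.

Work in $D_{s/2}$. Translating the optimal points together produces a smooth function that touches $v$ from below at $x$. So $v$ is locally semiconvex as well as semiconcave, and $v\in C^{1,1}_{\rm loc}$. Almost everywhere,
$$\sum_it_iD^2u(x_i)\le D^2v\le PI,$$
and therefore $D^2v\in\Gamma_k$.

Each point of $E_P=\{v>u\}\cap D_{s/2}$ is interior to a segment on which $v$ equals the paraboloid. Thus
$$P\le\Delta v\le nP\quad\text{a.e. on }E_P .$$
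Off $E_P$ we have $D^2v=D^2u$ almost everywhere, so $T:=\Delta u\le nP$ there. The sets $E_P$ decrease and are eventually empty.

The formula for $v$ also gives $0\le v-u\le CP^{-\gamma}$. Here $\gamma=1$ in (a). In (b) we first subtract the tangent plane at $x$, and get $\gamma=\frac{1+\alpha}{1-\alpha}$.

Take a cutoff $0\le\chi\le1$ supported in $D_{s/2}$ and equal to one on $D_s$, with $|D^2\chi|\le Cs^{-2}$. Put $d\mu=\chi\,dx$. Each tensor $\sigma_j^{ab}(D^2u)$ is divergence free. Repeated integration by parts against nested cutoffs gives the usual bound $\int_{D_{s/2}}\sigma_{k-1}(D^2u)\le Cs^{-N}$. Enlarging $N$, we deduce
$$\int_{E_P}\sigma_k^{ij}(D^2u)(v-u)_{ij}\,d\mu=\int(v-u)\,\sigma_k^{ij}(D^2u)\,\chi_{ij}\,dx\le Cs^{-N}P^{-\gamma}.$$
By (4.1), the integrand on the left is at least $P/T-kK$. Hence
$$\int_{E_P}\frac PT\,d\mu\le kK\mu(E_P)+Cs^{-N}P^{-\gamma}.\tag{6.1}$$
Integrating $\Delta(u-v)$ in the same way gives
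$$\int_{E_P}\frac TP\,d\mu\le n\mu(E_P)+Cs^{-N}P^{-\gamma-1}.\tag{6.2}$$
Since $T\le nM$ and $p<\gamma$, Lemma 1(a) proves (b).

For (a), note that $T\ge1$, $\int T\,d\mu\le C_s$, and $P\mu(E_P)\le\int\Delta v\,d\mu\le C_s$. Let $Q\ge2P_0$ and $M_Q=\min(M,Q)$. Integrating (6.1) over $P\in[P_0,Q]$ gives
$$\int\frac{M_Q^2}T\,d\mu\le C_s\log Q .$$
By Cauchy–Schwarz, $\int M_Q\,d\mu\le C_s\sqrt{\log Q}$.

Up to a $\mu$-null set, $\{T>nQ\}\subset E_P$ for $P\le Q$. Integrating (6.2) over $[P_0,Q]$ therefore yields
$$\log\frac Q{P_0}\int_{\{T>nQ\}}T\,d\mu\le n\int M_Q\,d\mu+C_s\le C_s\sqrt{\log Q}.$$
This proves (a). ∎

*Proof of Theorem C.* For (1), approximate $u$ on the ball $B$ given by strict $k$-convexity. On a slightly smaller ball, the approximations are uniformly Lipschitz by Lemma 4, and they exceed $h$ on its boundary. Near $x_0$ they lie a fixed distance below $h$. Apply (5.7), then Proposition 6(b), and pass to the limit using $|D^2u|\le\Delta u$.

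For (2), apply Lemma 4 and Proposition 6(a) on balls. The Hessians of the approximations are equi-integrable, so they converge weakly in $L^1$. The bound passes to the limit by weak lower semicontinuity of $\int(\Delta u-t)_+$, since $\Delta u\le2(\Delta u-t)_+$ on $\{\Delta u>2t\}$. ∎

## 7. The boundary and proof of Theorem B

By [CNS], there are an admissible defining function $\rho\in C^\infty(\overline\Omega)$, negative in $\Omega$, and an admissible $h\in C^\infty(\overline\Omega)$ with $\sigma_k(D^2h)=\frac12$ and $h=\varphi$ on $\partial\Omega$. Comparison gives
$$h+C\rho\le u\le h+c\rho .$$
Let $d$ be the signed distance to $\partial\Omega$, positive inside, and let $\nu$ be the inward normal. Then $h-u\asymp d$, and Lemma 4 gives $|Du|\le C$. Set
$$U=u-h,\qquad w=U/\rho\in[c,C].$$

**Lemma 7.** For $x_0\in\partial\Omega$ and small $r$, we have $\operatorname{osc}_{\Omega\cap B_r(x_0)}w\le Cr^\beta$, where $\beta=\frac1{6k}$.

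*Proof.* Let $\sigma>0$ be small.

**Step 1: tangential comparison.** Take $y_0\in\partial\Omega$ with $|y_0-x_0|\le\sigma$. Choose a rigid motion $R$, within $C\sigma$ of the identity, that carries $(x_0,\nu(x_0))$ to $(y_0,\nu(y_0))$. Near $\partial\Omega$,
$$|d(Rx)-d(x)|\le C\sigma|x-x_0|^2,\qquad|D^2(h\circ R-h)|\le C\sigma .$$
Put $t=\sigma^{1/2}$ and $s=C_2\sigma^{1/(2k)}$. On $D=\Omega\cap R^{-1}\Omega\cap\{\rho>-t\}$, define
$$V=h+U\circ R+s\rho+\frac s{4t}\rho^2-C_1\sigma|x-x_0|^2 .$$

If $x$ or $Rx$ lies on $\partial\Omega$, then $|U(Rx)-U(x)|\le C\sigma|x-x_0|^2$. If $\rho(x)=-t$, then $|U(Rx)-U(x)|\le C\sigma\le\frac34st$. So $V\le u$ on $\partial D$ when $C_1$ is large.

Inside $D$,
$$D^2V=D^2(u\circ R)+s\Big(1+\frac\rho{2t}\Big)D^2\rho+\frac s{2t}D\rho\otimes D\rho+O(\sigma).$$
The error is absorbed by $\frac s4D^2\rho$. Hence $V$ is admissible, and
$$\sigma_k(D^2V)\ge cs^k/t=cC_2^k>K$$
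when $C_2$ is large. By comparison, $V\le u$ in $D$.

Evaluate this inequality on the normal at $x_0$, and then exchange $x_0$ and $y_0$. We obtain
$$|w(y_0+a\nu(y_0))-w(x_0+a\nu(x_0))|\le\epsilon:=C\sigma^{1/(2k)}\qquad(0<a\le\sigma).\tag{7.1}$$

**Step 2: normal comparison.** Now let
$$D=\{y+a\nu(y):\ y\in\partial\Omega,\ |y-x_0|<\sigma,\ 0<a<\sigma^3\},$$
and put $w_0=w(x_0+\sigma^3\nu(x_0))$. With $N=C_4\sigma^{-2}$, define
$$G=\epsilon+C_3\frac{|x-x_0|^2}{\sigma^2}+N(C_3\sigma^3+\rho),\qquad V_\pm=h+(w_0\pm G)\rho .$$
For large $C_3$ we have $C_3\sigma^3+\rho\ge0$ in $D$, and $|w-w_0|\le G$ on the sides of $D$. The same bound holds on the top by (7.1). Since $\rho=0$ on the bottom, $V_+\le u\le V_-$ on $\partial D$.

Write $D^2V_\pm=D^2h+(w_0\pm G)D^2\rho\pm J$. By Cauchy–Schwarz,
$$J=D\rho\otimes DG+DG\otimes D\rho+\rho D^2G\ge N\,D\rho\otimes D\rho-C(C_4^{-1}+C_4\sigma)I .$$
Choose $C_4$ large and then $\sigma$ small. Since $D^2h$ stays in a compact subset of $\Gamma_k$ and $w_0+G\ge0$, the function $V_+$ is admissible, with $\sigma_k(D^2V_+)\ge cN>K$. Also $\Delta V_-\le C-cN<0$.

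Comparison gives $V_+\le u\le V_-$ in $D$, that is, $|w-w_0|\le G$. On $\Omega\cap B_{\sigma^3/2}(x_0)$ we have $G\le C\sigma^{1/(2k)}$. This proves the lemma. ∎

*Proof of Theorem B.* Since $u=h+w\rho$, Lemma 7 shows that $Du$ is $C^\beta$ along $\partial\Omega$. It also shows that $u$ differs from its tangent plane at $x_0\in\partial\Omega$ by at most $C|x-x_0|^{1+\beta}$.

Subtract the tangent plane at the boundary point nearest to $x$, and apply Lemma 4 on $B_{d(x)}(x)$. This gives
$$|Du(x)-Du(x_0)|\le C|x-x_0|^\beta\qquad(x\in\overline\Omega,\ x_0\in\partial\Omega).\tag{7.2}$$
Proposition 5 applies with $D=\Omega$ and $\eta\asymp d$. So (5.7) gives
$$[Du]_{C^\alpha(B_{d(x)/32}(x))}\le C/d(x).\tag{7.3}$$

Let $r=|x-y|$ be small. Use (7.2) if $d(x)\le r^{\alpha/2}$, and (7.3) otherwise. In both cases,
$$|Du(x)-Du(y)|\le Cr^{\alpha\beta/2}.$$
This is the global Hölder estimate for the gradient.

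Proposition 6(b) now gives $\int_{\{d>s\}}(\Delta u)^p\le Cs^{-N}$ with $p=1+c(n)/K$. The divergence theorem and (7.2) give $\int_{\{0<d<2s\}}\Delta u\le Cs^\beta$. By Hölder's inequality, for $0<\vartheta<1$,
$$\int_{\{s<d<2s\}}(\Delta u)^{1+\vartheta(p-1)}\le Cs^{\beta(1-\vartheta)-N\vartheta}.$$
Choose $\vartheta=\vartheta(n)>0$ so that the exponent of $s$ is positive, and sum over dyadic $s$. Since $|D^2u|\le\Delta u$, the $W^{2,1+\varepsilon}$ estimate follows with $\varepsilon=c(n)/K$. ∎
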